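\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[mathscr]{euscript}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\OO}{\mathscr O}
\newcommand{\CC}{\mathscr C}
\newcommand{\VV}{\mathscr V}
\newcommand{\Sch}{\mathscr S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\U}{\mathbf U^+}
\newcommand{\sW}{\mathsf W}
\newcommand{\sC}{\mathsf C}
\newcommand{\sF}{\mathsf F}
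\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title{An integral Steinberg equivalence for Schur algebras and reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper lifts the Steinberg equivalence $N\mapsto\St\otimes N^{(1)}$ from
characteristic~$p$ to the ring $\Z_{(p)}$, for every root system and every prime,
and gives the corresponding equivalences for the special isogenies.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove that the representation theory of a split reductive group
over the local ring $\Z_{(p)}$ is self-similar. Over a field of characteristic~$p$
this is classical. Twisting by Frobenius and then tensoring with the Steinberg
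module identifies the category of all representations with one of its own direct
summands. This accounts for the recursive shape of Donkin's classification of the
blocks of the Schur algebras~\cite{Do4}, and of its extension to the truncated Schur
algebras by Mathas and Soriano~\cite{MS}. The main reduction in \cite[\S3.5]{MS} is
that the pattern of non-zero Jantzen coefficients repeats in the same way. These
coefficients are invariants of an integral form, so the Frobenius twist does not
explain why they should repeat. Our main result says that the integral forms
themselves repeat, up to Morita equivalence.

There is no evident candidate for such an equivalence, because the Frobenius twist
does not lift even to $\Z/p^2$. For example, on a lift of the twisted natural module
of $\mathrm{SL}_2$ both root vectors would act as zero, whereas their commutator
would have eigenvalues~$\pm p$. We show that, once the twist is tensored with the
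Steinberg module, it lifts functorially to characteristic zero.

The theme of \cite{MS} is that the terms of the Jantzen sum formula control much of
the representation theory. We work with a deformed category~$\mathcal O$ in which
these terms determine the whole category (Theorem~\ref{comparison}). The method of
reducing to primes of height one is due to Soergel, to Andersen, Jantzen and
Soergel~\cite{AJS} and to Fiebig~\cite{Fi}, and our comparison argument is close in
spirit to Rouquier's uniqueness theorem for highest weight covers~\cite{Ro}. Two
things make the method work here for every prime. First, in mixed characteristic the
factors of the Shapovalov determinant are pairwise coprime, although they are not so
modulo~$p$. Secondly, the Whittaker functor detects singular vectors with arbitrary
coefficients (Proposition~\ref{detect}).

We now set up the notation for the main result. Fix a prime $p$ and set $\OO=\Z_{(p)}$
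and $k=\OO/p\OO$. Let $G$ be a split reductive group over $\OO$ with simply connected
derived subgroup, such as $\mathrm{GL}_n$. Let $(X,\Phi,Y,\Phi^\vee)$ be its root
datum, choose positive roots $\Phi^+$, and fix $\rho\in X$ such that
$\langle\rho,\alpha^\vee\rangle=1$ for all simple roots $\alpha$. Let $\Rep G$ be the
category of representations of $G$ which are finitely generated over~$\OO$. A
\textbf{lattice} is a representation which is free over $\OO$.

For $\lambda\in X$ let $H^i(\lambda)=H^i(G/B^-,\mathcal L(\lambda))\in\Rep G$, where
$B^-$ is the negative Borel subgroup. If $\lambda$ is dominant then we have the Weyl
lattice $\Delta(\lambda)$, the dual Weyl lattice $\nabla(\lambda)=H^0(\lambda)$ and the
simple module $L(\lambda)$, which is a vector space over~$k$. The \textbf{Steinberg
module} is $\St=L((p-1)\rho)$. If $pN=0$ then $N^{(1)}$ is the Frobenius twist of~$N$.

Let $G'$ be a second such group, whose data we mark with primes. A
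\textbf{$p$-isogeny} is an injective homomorphism $\phi\colon X'\to X$ with finite
cokernel, together with a bijection $\alpha\mapsto\alpha'$ from $\Phi$ to~$\Phi'$
which preserves positivity, such that
$$\phi(\alpha')=d_\alpha\alpha\quad\text{and}\quad
  \phi^\vee(\alpha^\vee)=d_\alpha\alpha'^\vee,\qquad\text{where }d_\alpha\in\{1,p\}.$$
Here $\phi^\vee\colon Y\to Y'$ is the transpose of $\phi$. For $\lambda\in X'$ set
$$\tilde\lambda=\phi(\lambda+\rho')-\rho.$$
The \textbf{Steinberg component} $\Rep_\phi G$ is the full subcategory of
representations whose simple subquotients all have the form $L(\tilde\lambda)$. In the
\textbf{Frobenius case} we have $G'=G$, $\rho'=\rho$ and $\phi(\lambda)=p\lambda$, so
that $\tilde\lambda=p\lambda+(p-1)\rho$.

\begin{MainTheorem}
Let $\phi$ be a $p$-isogeny. Then $\Rep_\phi G$ is a direct summand of $\Rep G$, and
there is an $\OO$-linear equivalence $\sF\colon\Rep G'\to\Rep_\phi G$ with the following
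properties.
\begin{enumerate}
\item If $\lambda\in X'$ is dominant then $\sF$ sends $\Delta'(\lambda)$,
  $\nabla'(\lambda)$ and $L'(\lambda)$ to $\Delta(\tilde\lambda)$,
  $\nabla(\tilde\lambda)$ and $L(\tilde\lambda)$.
\item $\sF H'^i(\lambda)\cong H^i(\tilde\lambda)$, for all $\lambda\in X'$ and $i\ge0$.
\item In the Frobenius case $\sF N\cong\St\otimes N^{(1)}$, naturally for all
  representations $N$ with $pN=0$.
\end{enumerate}
\end{MainTheorem}

Thus, not only the Jantzen coefficients but the Jantzen filtrations themselves are
self-similar. Write $J_i(\lambda)$ for the $i$th term of the Jantzen filtration of
$\Delta(\lambda)/p\Delta(\lambda)$.

\begin{Corollary}\label{Jantzen}
In the Frobenius case the following hold for all $i\ge0$.
\begin{enumerate}
\item $J_i(\tilde\lambda)\cong\St\otimes J_i(\lambda)^{(1)}$, for $\lambda$ dominant.
\item $\Ext^i_G(\Delta(\tilde\mu),\Delta(\tilde\lambda))\cong
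  \Ext^i_G(\Delta(\mu),\Delta(\lambda))$ as $\OO$-modules, for $\lambda,\mu$ dominant.
\item As an $\OO$-module, $H^i(\tilde\lambda)$ is a direct sum of $p^{|\Phi^+|}$ copies
  of $H^i(\lambda)$, for all $\lambda\in X$.
\end{enumerate}
\end{Corollary}

Let $\Lambda$ be a set of partitions of $r$ which is \textbf{cosaturated}, that is,
closed upwards under dominance. As in \cite{MS}, the truncated Schur algebra
$\Sch_\OO(\Lambda)$ is the endomorphism algebra of the direct sum of the permutation
modules of $\OO\mathfrak S_r$ indexed by~$\Lambda$.

\begin{Corollary}\label{Schur}
Suppose that the partitions in $\Lambda$ have at most $n$ parts and that $0\le c<p$.
Let $\rho=(n-1,\dots,1,0)$ and let $\Lambda'$ be the set of partitions $\lambda$, with at
most $n$ parts, such that $p\lambda+(p-1)\rho+(c^n)\in\Lambda$. Then $\Sch_\OO(\Lambda')$
is Morita equivalent to the direct summand of the algebra $\Sch_\OO(\Lambda)$ whose
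simple modules are indexed by the partitions $p\lambda+(p-1)\rho+(c^n)$.
\end{Corollary}

The special isogenies give equivalences between different groups. For example, over
$\Z_{(2)}$ the category of representations of $\mathrm{Sp}_{2n}$ is equivalent to the
category of spin representations of $\mathrm{Spin}_{2n+1}$ (Example~\ref{spin}).

Modulo $p$, the Frobenius case of the Main Theorem is the classical equivalence
\cite[II.10.5]{Ja}, \cite[Theorem~3.1]{An2}, together with the theorem of
Andersen~\cite{An1} and Haboush~\cite{Ha}. It is closely related to the Frobenius
contraction of Gros and Kaneda~\cite{GK}. All of these results use the Frobenius
kernel, which exists only in characteristic~$p$. In rank one, a related
self-similarity of the Temperley--Lieb algebras was found by Orme\~no Bast\'\i as and
Ryom-Hansen~\cite{OR} using seminormal forms. Our theorem is also reminiscent of
Berthelot's Frobenius descent for arithmetic $\mathcal D$-modules~\cite{Be}, which we
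do not use. The categories in Section~2 are mixed characteristic versions of the
modular category $\mathcal O$ of Losev~\cite{Lo1} and of Riche and Situ~\cite{RS}.
Situ~\cite{Si} described the Steinberg block of the quantum analogue at a root of unity.
The use of Whittaker coinvariants as a Soergel functor goes back to Kostant and
Backelin~\cite{Ba}; see also~\cite{Lo2}.

The result has two limitations. We treat only the parameter $q=1$, so we prove
nothing about the other $q$-Schur algebras in \cite{MS}. Moreover, we obtain $\sF$ from a
uniqueness theorem, and we have no closed formula for it on lattices.

\section{Jantzen graphs and equivalences}

This section attaches a deformed category $\mathcal O$ and a labelled graph to a
suitable lattice in the Lie algebra of $G$, and shows that the graph determines the
category.

\subsection{Scalings and weight modules}
Let $\g=Y\oplus\bigoplus_{\alpha\in\Phi}\Z e_\alpha$ be the Chevalley form of the Lie
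algebra of $G$, where $[e_\alpha,e_{-\alpha}]=\alpha^\vee$. Set
$e_\alpha^{(n)}=e_\alpha^n/n!$. Let $\U\subset U(\g_\Q)$ be the ring generated by the
$e_\alpha^{(n)}$ with $\alpha\in\Phi^+$, or equivalently with $\alpha$ simple. The ordered
monomials $\prod_{\alpha>0}e_\alpha^{(n_\alpha)}$ are a $\Z$-basis of $\U$. Write
$\mu\le\lambda$ if $\lambda-\mu$ is a sum of positive roots, and fix a homomorphism
$\hgt\colon X\to\Q$ which is positive on $\Phi^+$.

\begin{Definition}\label{scaling}
A \textbf{scaling} of $\g$ is a subgroup of finite index
$$\fl=\fl^0\oplus\bigoplus_{\alpha\in\Phi}\Z d_\alpha e_\alpha,\qquad
  \text{with }\fl^0\subseteq Y\text{ and }d_\alpha=d_{-\alpha}>0,$$
which is stable under all of the operators $\ad e_\alpha^{(n)}$, for $\alpha\in\Phi$, and
for which each $d_\alpha\alpha^\vee$ is a primitive element of $\fl^0$.
\end{Definition}

Since the derived subgroup of $G$ is simply connected, $\g$ is itself a scaling. So is
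$p\g$. Fix a scaling $\fl$. It is a Lie subring of $\g$. For $\alpha\in\Phi^+$ set
$f_\alpha=d_\alpha e_{-\alpha}$, and let $\fl^-$ be the span of these elements. As $\fl$
is stable under $\ad\U$, the product $H=U(\fl)\,\U$ is a subring of $U(\g_\Q)$. By the PBW
theorem,
$$H=U(\fl^-)\otimes\Sym(\fl^0)\otimes\U.$$

Take a second copy $\{x_h\mid h\in\fl^0\}$ of $\fl^0$. Let $R$ be the localization of its
symmetric algebra at the maximal ideal generated by $p$ and the $x_h$. Then $R$ is a
noetherian local unique factorization domain. Let $\fm$ be its maximal ideal and $Q$ its
field of fractions, and set $A=U(\fl^-)\otimes R$. In the rest of this section,
unadorned tensor products of $R$-modules are over $R$.

A \textbf{weight module} is an $X$-graded $(H\otimes R)$-module $M$ such that each
$h\in\fl^0$ acts on $M_\mu$ as the scalar $x_h+\langle\mu,h\rangle$. All submodules and
homomorphisms are graded. Let $\CC$ be the category of weight modules which are finitely
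generated over $A$. It is abelian because $A$ is noetherian. A weight vector is
\textbf{singular} if it is killed by the augmentation ideal of $\U$. The \textbf{Verma
module} $M(\lambda)=Av_\lambda$ is free of rank one over $A$, and $\Hom(M(\lambda),M)$ is the
set of singular vectors in~$M_\lambda$.

Define $\sC M=M/\fl^-M$ and let $\bar v$ be the image of $v\in M$ in this graded
$R$-module. By the graded Nakayama lemma, a morphism in $\CC$ is surjective if and only if it
becomes surjective after applying~$\sC$.

Let $\VV$ be the full subcategory of $\CC$ of modules which have a homogeneous $A$-basis.
The \textbf{highest weights} of $M\in\VV$ are the weights of such a basis or, equivalently,
the weights of $\sC M$. Since $R$ is local, finitely generated graded projective
$A$-modules are free. Hence, $\VV$ is closed under extensions, direct summands and kernels
of surjections.

A subset $\Omega$ of $X$ is \textbf{cosaturated} if it is closed upwards under $\le$. Let
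$M[\Omega]$ be the submodule of $M$ generated by the weight spaces $M_\nu$, for
$\nu\in\Omega$.

\begin{Lemma}\label{flags}
Suppose that $M\in\VV$.
\begin{enumerate}
\item If $\Omega$ is cosaturated then $M[\Omega]$ and $M/M[\Omega]$ belong to $\VV$. Their
  highest weights lie in $\Omega$ and $X\setminus\Omega$, respectively.
\item $M$ has a filtration by Verma modules. If $\lambda$ is its only highest weight then
  $M$ is a direct sum of copies of $M(\lambda)$.
\item There is a natural isomorphism
  $M\otimes Q\cong\bigoplus_\nu M(\nu)\otimes(\sC M)_\nu\otimes Q$, and there are no
  non-zero homomorphisms between the summands for different~$\nu$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix a homogeneous basis of $M$. If $\nu\in\Omega$ then $M_\nu$ lies in the $A$-span of the
basis vectors whose weights are in $\Omega$. By the triangular decomposition of $H$ this
span is $M[\Omega]$, which proves~(a). If $\lambda$ is the only highest weight then the basis
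vectors are singular, so (b) follows from~(a).

Consider the Casimir element of a non-degenerate invariant form on $\g_\Q$. The difference
between its eigenvalues on $M(\nu)\otimes Q$ and $M(\eta)\otimes Q$ is a non-constant
polynomial in the $x_h$ whenever $\nu\ne\eta$. Hence, (c) follows from (b) by taking
generalized eigenspaces.
\end{proof}

For $c\in\Q$ let $\CC_{\le c}$ be the full subcategory of $\CC$ of modules whose weights all
have height at most $c$.

\begin{Lemma}\label{projectives}
The category $\CC_{\le c}$ has enough projectives. They are the objects $P$ of
$\VV\cap\CC_{\le c}$ such that every surjection onto $P$ from an object of $\VV\cap\CC_{\le c}$
splits.
\end{Lemma}

\begin{proof}
Suppose that $\hgt\mu\le c$. Let $I$ be the sum of the weight spaces $\U_\beta$ with
$\hgt(\mu+\beta)>c$. Place the identity element of $\U/I$ in weight $\mu$ and induce
from $\Sym(\fl^0)\otimes\U\otimes R$ to $H\otimes R$. The resulting module $A\otimes_\Z\U/I$
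belongs to $\VV\cap\CC_{\le c}$ and represents the exact functor $M\mapsto M_\mu$ on
$\CC_{\le c}$. Both statements follow.
\end{proof}

\subsection{The Jantzen graph}
For $\lambda\in X$, $\alpha\in\Phi^+$ and $m\in\Z$ define
$$\ell(\lambda,\alpha,m)=x_{d_\alpha\alpha^\vee}
      +d_\alpha\bigl(\langle\lambda+\rho,\alpha^\vee\rangle-m\bigr)\in R.$$
Let $\mathcal P$ be Kostant's partition function. The action of $\U$ gives a pairing
$\U_\beta\times M(\lambda)_{\lambda-\beta}\to Rv_\lambda$, and its determinant is
\begin{equation}\label{Shapovalov}
  \pm\prod_{\alpha\in\Phi^+}\prod_{m\ge1}\ell(\lambda,\alpha,m)^{\mathcal P(\beta-m\alpha)}.
\end{equation}
Up to a non-zero rational number this is Shapovalov's formula; see \cite{Sh} or
\cite[\S\S5.8--5.9]{Hu}. To fix the constant, recall from the same sources that, in the PBW
bases, the leading term of the determinant is the product of the leading terms of the
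diagonal entries. Moreover, the diagonal entry for $\prod e_\alpha^{n_\alpha}$ and
$\prod e_{-\alpha}^{n_\alpha}$ has leading term $\pm\prod n_\alpha!\,(\alpha^\vee)^{n_\alpha}$.
In our bases this becomes $\pm\prod(x_{d_\alpha\alpha^\vee})^{n_\alpha}$, so the constant
is $\pm1$.

The factors in \eqref{Shapovalov} correspond to the terms of the Jantzen sum formula for
a Verma module. This motivates the next definition.

\begin{Definition}
The \textbf{Jantzen graph} $\Gamma$ of $\fl$ has vertex set $X$. It has an edge
$\lambda\to\lambda-m\alpha$ with label $\ell(\lambda,\alpha,m)$ whenever $\alpha\in\Phi^+$,
$m\ge1$ and $\ell(\lambda,\alpha,m)\in\fm$.
\end{Definition}

Each label is a prime element of $R$ because $d_\alpha\alpha^\vee$ is primitive. Since
$\ell(\lambda+m\alpha,\alpha,m)=\ell(\lambda,\alpha,-m)$, the edges which start or end at
$\lambda$ have labels $\ell(\lambda,\alpha,m)$ for distinct pairs $(\alpha,m)$. No two of
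these polynomials are proportional. Therefore,
\begin{equation}\label{GKM}
\text{a prime $\fq$ of height one contains the label of at most one edge at each vertex.}
\end{equation}
Throughout, $\fq$ is a prime ideal of $R$ of height one and $E_\fq=Q/R_\fq$. The natural map
$Q/R\to\bigoplus_\fq E_\fq$ is injective because $R$ is a unique factorization domain.

\begin{Lemma}\label{local}
Suppose that $\mu\ne\lambda$. The $R_\fq$-module $\Hom(M(\mu),M(\lambda)\otimes E_\fq)$ has
length one if there is an edge $\lambda\to\mu$ with label in $\fq$. Otherwise it is zero.
\end{Lemma}

\begin{proof}
Let $K$ be the largest submodule of $M(\lambda)\otimes E_\fq$ with $K_\lambda=0$. It contains
every singular vector of weight different from $\lambda$. Its weight space $K_{\lambda-\beta}$
consists of the vectors killed by $\U_\beta$, so its length is the $\fq$-adic valuation of
\eqref{Shapovalov}. Hence, $K=0$ unless there is an edge $\lambda\to\nu$ with label in $\fq$.

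Suppose that there is such an edge. By \eqref{GKM}, $K_\eta$ has length $\mathcal P(\nu-\eta)$
for all $\eta$. In particular, $K_\nu$ has length one and consists of singular vectors. It
lies in the part of $M(\lambda)\otimes E_\fq$ killed by $\fq$, which is isomorphic to
$M(\lambda)\otimes\kappa$, where $\kappa$ is the residue field of $R_\fq$. Now
$A\otimes\kappa$ is an enveloping algebra over a field, so it is a domain. Therefore, $K_\nu$
generates a copy of $M(\nu)\otimes\kappa$, and comparing lengths shows that this is all
of~$K$. By \eqref{GKM} again, no edge starting at $\nu$ has its label in $\fq$. Hence, by
\eqref{Shapovalov}, every non-zero singular vector of $M(\nu)\otimes\kappa$ has weight $\nu$.
\end{proof}

Suppose that $M,N\in\VV$. By Lemma~\ref{flags}(c), every extension of $N$ by $M$ splits
over~$Q$. Choosing a splitting shows that the extension is isomorphic to
\begin{equation}\label{pullback}
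  \{(a,b)\in(M\otimes Q)\oplus N\mid a+M=g(b)\},
\end{equation}
for some homomorphism $g\colon N\to M\otimes Q/R$. Conversely, every such $g$ gives an
extension. The same is true over $R_\fq$.

For $\Sigma\subseteq X$ let $\VV_\Sigma$ consist of the modules in $\VV$ whose highest weights
lie in $\Sigma$, and let $\CC_\Sigma$ be the full subcategory of their quotients.

\begin{Corollary}\label{blocks}
\leavevmode
\begin{enumerate}
\item If $\Sigma$ is a union of connected components of $\Gamma$ then
  $\CC=\CC_\Sigma\oplus\CC_{X\setminus\Sigma}$.
\item If $N\in\VV$ then $N\otimes R_\fq$ is a direct sum of modules with Verma filtrations,
  one for each connected component of the subgraph of $\Gamma$ in which we keep only the edges
  with label in $\fq$. The highest weights of each summand lie in that component.
\end{enumerate}
\end{Corollary}

\begin{proof}
By Lemma~\ref{local} and \eqref{pullback}, in either case there are no non-split extensions
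between Verma modules from different components. There are no homomorphisms between them by
Lemma~\ref{flags}(c). This proves (b), and shows that
$\VV=\VV_\Sigma\oplus\VV_{X\setminus\Sigma}$. By Lemma~\ref{projectives}, the projectives in
each category $\CC_{\le c}$ decompose in the same way, which proves (a).
\end{proof}

\subsection{The Whittaker functor}
Let $\psi\colon A\to R$ be the $R$-algebra homomorphism with $\psi(f_\alpha)=1$ if $\alpha$ is
simple and $\psi(f_\alpha)=0$ otherwise. For a weight module $M$ define $\sW M=R\otimes_AM$,
where $A$ acts on $R$ via $\psi$, and let $w\colon M\to\sW M$ be the natural map. The functor
$\sW$ is exact on $\VV$, and $\sW M(\lambda)=R$.

The next result is what lets us pass from the primes of height one back to $R$.

\begin{Proposition}\label{detect}
Suppose that $M\in\VV$ and that $E$ is any $R$-module. Then every non-zero submodule of
$M\otimes E$ has non-zero image in $\sW M\otimes E$.
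\end{Proposition}

\begin{proof}
A Verma filtration of $M$ splits over $A$, so by induction we may assume that $M=M(\lambda)$.
A non-zero submodule contains a singular vector $\theta\ne0$, say of weight $\lambda-\beta$.
We show that $w(\theta)\ne0$. Write $\beta=\sum b_i\alpha_i$ in terms of the simple roots. Then
$w(\theta)$ is the coefficient of $\prod f_{\alpha_i}^{b_i}v_\lambda$ when $\theta$ is written
in the PBW basis.

Let $\fl^{\ge0}$ be the part of $\fl$ of non-negative weight, set $V=\fl/\fl^{\ge0}$, and let
$y_i$ be the image of $f_{\alpha_i}$ in $V$. As $v_\lambda$ is singular,
$u\,zv_\lambda=(\ad u)(z)v_\lambda$ for $u\in\U$ and $z\in U(\fl)$. Hence, $\U$ preserves the
PBW filtration of $M(\lambda)\otimes E$, and the associated graded module is
$\Sym(V)\otimes_\Z E$ with the adjoint action. The leading term of $\theta$ is a non-zero
$\U$-invariant of weight $-\beta$. Therefore, it is enough to prove the following claim.

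\smallskip
\noindent\textit{For any abelian group $E$, the coefficient of $\prod y_i^{b_i}$ in a non-zero
$\U$-invariant $\sigma\in\Sym(V)\otimes_\Z E$ of weight $-\beta$ is non-zero.}
\smallskip

The claim says that a certain finite integer matrix is injective with coefficients in $E$. This
property passes to subgroups, extensions and direct limits. Hence, we may assume that $E$ is a
prime field.

Each $y_i$ is invariant and $\Sym(V)\otimes_\Z E$ is a polynomial ring. So we can write
$\sigma=\tau\prod y_i^{a_i}$, where $\tau$ is invariant and not divisible by any $y_i$. Let
$-\gamma$ be the weight of $\tau$, so that $\gamma\ge0$. For each $i$, the image of $\tau$ in
$\Sym(V/\Z y_i)\otimes_\Z E$ is non-zero. Now $V/\Z y_i$ is the quotient of $\fl$ by its
intersection with a minimal parabolic subalgebra, so it is a module for the group
$\mathrm{SL}_2$ attached to $\alpha_i$. In a rational $\mathrm{SL}_2$-module, a non-zero weight
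vector which is killed by all $e_{\alpha_i}^{(n)}$, for $n>0$, has dominant weight. Therefore,
$\langle\gamma,\alpha_i^\vee\rangle\le0$ for all~$i$. As $\gamma\ge0$ this forces $\gamma=0$.
Hence, $\tau$ is a scalar, which proves the claim.
\end{proof}

A \textbf{marked lattice} is a free $R$-module $L$ of finite rank together with an $X$-grading
of the vector space $L\otimes Q$. Let $\pi_\nu$ be the projection onto the component of degree
$\nu$. A morphism of marked lattices is an $R$-linear map which preserves the grading over $Q$.
By Lemma~\ref{flags}(c), if $M\in\VV$ then $\sW M$ is a marked lattice, with
$$\sW M\otimes Q=\bigoplus_\nu(\sC M)_\nu\otimes Q.$$

\begin{Corollary}\label{full}
The functor $\sW$ from $\VV$ to marked lattices is fully faithful.
\end{Corollary}

\begin{proof}
By Lemma~\ref{flags}(c), a morphism $\sW N\to\sW M$ comes from a unique homomorphism
$N\otimes Q\to M\otimes Q$. The image of the induced map $N\to M\otimes Q/R$ is killed by $w$,
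so it is zero by Proposition~\ref{detect}.
\end{proof}

We next show that the extensions in $\VV$ can be read off from the marked lattices and the
Jantzen graph.

\begin{Proposition}\label{extensions}
Suppose that $N\in\VV$ has no highest weight $\nu\ge\lambda$. Let $f\colon\sW N\to Q/R$ be an
$R$-linear map, and let $f_\fq\colon\sW N\otimes R_\fq\to E_\fq$ be its localization at $\fq$.
Then the following are equivalent.
\begin{enumerate}
\item $f=\sW g$ for some homomorphism $g\colon N\to M(\lambda)\otimes Q/R$.
\item Whenever $f_\fq\ne0$ there is an edge $\lambda\to\mu$ with label in $\fq$, the map
  $f_\fq$ vanishes on the kernel of $\pi_\mu$, and $\fq f_\fq=0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Fix $\fq$. Using Corollary~\ref{blocks}(b) write $N\otimes R_\fq=N^0\oplus N^1$, where $N^0$ is
the summand for the component containing $\lambda$. By Lemma~\ref{local},
$\Hom(N^1,M(\lambda)\otimes E_\fq)=0$. By \eqref{GKM} and the assumption on $N$, we have $N^0=0$
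unless there is an edge $\lambda\to\mu$ with label in $\fq$. If there is such an edge then $N^0$ is
a direct sum of copies of $M(\mu)\otimes R_\fq$, and $\sW N^1$ is the kernel of $\pi_\mu$ on
$\sW N\otimes R_\fq$. Moreover, by Lemma~\ref{local} and Proposition~\ref{detect}, $w$ identifies
$\Hom(M(\mu),M(\lambda)\otimes E_\fq)$ with the submodule of $E_\fq$ killed by~$\fq$.

Consequently, (b) holds if and only if, for every $\fq$, there is a homomorphism
$g_\fq\colon N\to M(\lambda)\otimes E_\fq$ which induces $f_\fq$. In particular, (a) implies (b).

Conversely, suppose that the maps $g_\fq$ exist. Almost all of the $f_\fq$ are zero, so we may
take almost all of the $g_\fq$ to be zero. Their sum is a homomorphism
$g\colon N\to M(\lambda)\otimes E$, where $E=\bigoplus_\fq E_\fq$, and $\sW g=f$ takes values in
$Q/R\subseteq E$. The image of $N$ in $M(\lambda)\otimes E/(Q/R)$ is therefore killed by $w$. It is
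zero by Proposition~\ref{detect}, so $g$ takes values in $M(\lambda)\otimes Q/R$.
\end{proof}

The marked lattice also remembers $\sC M$, and part of the action of $\U$.

\begin{Lemma}\label{components}
Suppose that $M\in\VV$ and $v\in M_\mu$.
\begin{enumerate}
\item $\pi_\nu w(v)=0$ unless $\nu\ge\mu$, and $\pi_\mu w(v)=\bar v$.
\item If $\nu=\mu+n\alpha$, where $\alpha$ is simple and $n\ge0$, then
  $$\ell(\nu,\alpha,1)\cdots\ell(\nu,\alpha,n)\,\pi_\nu w(v)=\overline{e_\alpha^{(n)}v}.$$
\item If $\Omega$ is cosaturated then
  $$\{u\in\sW M\mid\pi_\nu u=0\text{ for all }\nu\notin\Omega\}=\sum_{\eta\in\Omega}w(M_\eta).$$
\end{enumerate}
In particular, $(\sC M)_\mu$ is the image under $\pi_\mu$ of the lattice in \textup{(c)}, for
$\Omega=\{\nu\mid\hgt\nu\ge\hgt\mu\}$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{flags}(c), it is enough to check (a) and (b) in the modules $M(\eta)\otimes Q$.
There (a) is clear, and both sides of (b) vanish unless $\eta=\nu$. If $\eta=\nu$ then (b) is
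the $\mathfrak{sl}_2$ identity
$e_\alpha^{(n)}f_\alpha^nv_\nu=\prod_{j=1}^n\ell(\nu,\alpha,j)v_\nu$. Both sides of (c) are
equal to $\sW(M[\Omega])$, by Lemma~\ref{flags}(a) and the exactness of $\sW$. The last statement
follows from (a) and~(c).
\end{proof}

\subsection{The Jantzen graph determines the category}
Let $\fl'$ be a scaling for a second group $G'$. Fix an isomorphism $\fl'^0\cong\fl^0$, and use
it to identify $R'$ with $R$. The next theorem is the goal of this section.

\begin{Theorem}\label{comparison}
Let $\lambda\mapsto\tilde\lambda$ be an isomorphism of labelled directed graphs from $\Gamma'$
onto a union $\Sigma$ of connected components of $\Gamma$. Assume that
$\hgt\tilde\lambda-\hgt'\lambda$ is constant. Then there is an $R$-linear equivalence
$\sF\colon\CC'\to\CC_\Sigma$ which sends $\VV'$ to $\VV_\Sigma$ and $M'(\lambda)$ to
$M(\tilde\lambda)$. Moreover, after relabelling the degrees by $\lambda\mapsto\tilde\lambda$,
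there is an isomorphism of functors $\sW\sF\cong\sW'$ from $\VV'$ to marked lattices, and this
induces an isomorphism $\sC\sF\cong\sC'$ on $\CC'$.
\end{Theorem}

\begin{proof}
We first show that $\sW'\VV'$ and $\sW\VV_\Sigma$ contain the same marked lattices, up to
isomorphism. We argue by induction on the rank. Let $0\ne M'\in\VV'$ and let $\lambda$ be a weight
of $M'$ of maximal height. By Lemma~\ref{flags} there is an exact sequence
$$0\longrightarrow M'(\lambda)^{\oplus a}\longrightarrow M'\longrightarrow N'\longrightarrow0,$$
where $N'\in\VV'$ and $N'_\lambda=0$. By induction $\sW'N'\cong\sW N$ for some $N\in\VV_\Sigma$.
By the assumption on the heights, $N$ has no highest weight $\nu\ge\tilde\lambda$.

Write $M'$ in the form \eqref{pullback}, for a homomorphism $g'$, and set
$f=\sW'g'\colon\sW'N'\to(Q/R)^a$. Then
$$\sW'M'\cong\{(s,u)\in Q^a\oplus\sW'N'\mid s+R^a=f(u)\},$$
with $Q^a$ in degree $\lambda$. Condition (b) of Proposition~\ref{extensions} involves only the
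marked lattice and the labelled graph. Applying that Proposition to each coordinate of $f$, first
for $\fl'$ and then for $\fl$, shows that $f=\sW g$ for some homomorphism
$g\colon N\to M(\tilde\lambda)^{\oplus a}\otimes Q/R$. The extension $M$ defined by $g$ belongs to
$\VV_\Sigma$, and $\sW M\cong\sW'M'$. The same argument works with the two categories interchanged.

By Corollary~\ref{full} we obtain an $R$-linear equivalence $\sF\colon\VV'\to\VV_\Sigma$ with
$\sW\sF\cong\sW'$. By the last statement of Lemma~\ref{components}, this isomorphism induces
$\sC\sF\cong\sC'$. Hence, $\sF$ preserves and reflects surjections. The kernel of a surjection in
$\VV$ lies in $\VV$, so $\sF$ also preserves short exact sequences.

Let $c_0=\hgt\tilde\lambda-\hgt'\lambda$. By Lemma~\ref{projectives} and
Corollary~\ref{blocks}(a), $\sF$ identifies the projectives of $\CC'_{\le c}$ with those of
$\CC_\Sigma\cap\CC_{\le c+c_0}$. Taking projective presentations extends it to an equivalence
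between these abelian categories. This extension agrees with $\sF$ on $\VV'\cap\CC'_{\le c}$,
because $\sF$ is exact there. So the extensions are compatible as $c$ increases, and together they
give the required equivalence. Finally, $\sC\sF\cong\sC'$ on all of $\CC'$ because both functors
are right exact.
\end{proof}

\section{Isogenies and Steinberg components}

To apply Theorem~\ref{comparison} we need to recognize the representations of $G$ inside $\CC$, and
to find two scalings whose Jantzen graphs match.

\subsection{Representations of $G$ as weight modules}
We use the following standard facts; see \cite[II.1, II.8, Appendices A and B]{Ja} and~\cite{Do1}.
Let $B$ be the positive Borel subgroup.
\begin{itemize}
\item Restriction from $G$ to $B$ is fully faithful. That is, a graded $\U$-linear map between
  representations of $G$ is a $G$-homomorphism.
\item If $V(\lambda)$ is the simple $\g_\Q$-module with dominant highest weight $\lambda$ and highest
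  weight vector $v^+$, then
  \begin{equation}\label{nabla}
  \nabla(\lambda)_{\lambda-\beta}=\{v\in V(\lambda)_{\lambda-\beta}\mid\U_\beta v\subseteq\OO v^+\}.
  \end{equation}
\item Every object of $\Rep G$ is a module for a generalized Schur algebra, so it is a quotient of a
  lattice with a $\Delta$-filtration. Dually, every lattice is the kernel of a homomorphism between
  lattices with $\nabla$-filtrations.
\end{itemize}

Let $\fl$ be any scaling. Let $\CC^0$ be the full subcategory of $\CC$ of modules which are killed
by all of the $x_h$. These are modules over $\OO=R/(x_h\mid h\in\fl^0)$. Restricting the action of
the distribution algebra of $G$ to $H$ gives an exact functor $\Rep G\to\CC^0$.

\begin{Lemma}\label{embedding}
The functor $\Rep G\to\CC^0$ is fully faithful. Any extension in $\CC^0$ of two lattices in $\Rep G$
belongs to $\Rep G$.
\end{Lemma}

\begin{proof}
The first statement holds because $H$ contains $\U$. Consider an extension of $N$ by $M$, where $M$
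and $N$ are lattices. Since $H\otimes\Q=U(\g_\Q)$, it splits over $\Q$ by complete reducibility. As
in \eqref{pullback}, it is the pullback of $M\otimes\Q\to M\otimes\Q/\OO$ along a graded $H$-linear
map $g\colon N\to p^{-a}M/M$, for some $a$. By the first statement $g$ is a $G$-homomorphism, so the
pullback is a representation of $G$.
\end{proof}

From now on we regard $\Rep G$ as a full subcategory of $\CC^0$. It is closed under kernels,
cokernels and direct summands. The dual Weyl lattices have a description which does not mention $G$.

\begin{Lemma}\label{recognize}
Suppose that $\lambda$ is dominant and that $N\in\CC^0$. Then $N\cong\nabla(\lambda)$ if and only if
the following conditions hold:
\begin{enumerate}
\item multiplication by $p$ is injective on $N$;
\item every non-zero subobject of $N$ contains $p^aN$, for some $a$; and,
\item $\Hom(M(\mu),N/pN)\ne0$ if and only if $\mu=\lambda$.
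\end{enumerate}
\end{Lemma}

\begin{proof}
The lattice $\nabla(\lambda)$ satisfies (a) and (b) because $V(\lambda)$ is simple. If
$v\in\nabla(\lambda)_\mu$ is singular modulo $p$, and $\mu\ne\lambda$, then $v/p\in\nabla(\lambda)$
by \eqref{nabla}. Hence, (c) holds as well.

Conversely, suppose that (a)--(c) hold. Then $N\otimes\Q$ is a simple highest weight $\g_\Q$-module,
by (a) and (b). A generator of the top weight space of $N$ is a non-zero singular vector modulo $p$,
so its weight is $\lambda$. Therefore, we may assume that $N\subset V(\lambda)$ and
$N_\lambda=\OO v^+$. Then $N\subseteq\nabla(\lambda)$ by \eqref{nabla}. The kernel of
$N/pN\to\nabla(\lambda)/p\nabla(\lambda)$ is zero in weight $\lambda$, so by (c) it has no non-zero
singular vectors. Hence, this kernel is zero. The two lattices have the same rank, so
$N=\nabla(\lambda)$ by Nakayama's lemma.
\end{proof}

The cohomology of line bundles can also be recovered from the inclusion $\Rep G\subset\CC^0$. Let
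$M^0(\mu)=M(\mu)\otimes_R\OO$. Let $w_0$ be the longest element of the Weyl group and set
$w_0\cdot\mu=w_0(\mu+\rho)-\rho$. Define
$$K(\mu)=R\ind_{B^-}^G(w_0\cdot\mu)\bigl[\,|\Phi^+|\,\bigr]\in D^b(\Rep G).$$

\begin{Lemma}\label{line bundles}
For $\mu\in X$ there is an isomorphism, natural in $V\in D^b(\Rep G)$,
$$\Hom_{D^b(\CC^0)}(M^0(\mu),V)\cong\Hom_{D^b(\Rep G)}(K(\mu),V).$$
\end{Lemma}

\begin{proof}
Both abelian categories are noetherian, so we may compute in their ind-completions. The
ind-completion of $\CC^0$ consists of the weight modules which are killed by the $x_h$ and on which
$\U$ acts locally finitely. The forgetful functor from this category to rational $B$-modules is exact.
Its left adjoint $U(\fl^-)\otimes_\Z-$ is also exact, and sends the rank one module $\mu$ to
$M^0(\mu)$. Hence, the left hand side is $\Hom_{D(B)}(\mu,V)$. By Frobenius reciprocity and the
tensor identity, this is
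$$\Hom_{D(G)}\bigl(\OO,V\otimes^L_\OO R\ind_B^G(-\mu)\bigr)
  \cong\Hom_{D(G)}\bigl(R\ind_B^G(-\mu)^*,V\bigr),$$
where $*$ is the derived dual over $\OO$. Finally,
$R\ind_B^G(-\mu)\cong R\ind_{B^-}^G(-w_0\mu)$, and the dual of this complex is $K(\mu)$ by Serre
duality.
\end{proof}

\subsection{The scaling attached to an isogeny}
For the rest of the paper fix a $p$-isogeny $\phi$. For $G$ we use the scaling $\fl=\g$. For $G'$ we
use
$$\fl'=\phi^\vee(Y)\oplus\bigoplus_{\alpha\in\Phi}\Z d_\alpha e_{\alpha'},$$
where the $d_\alpha$ are now the integers attached to $\phi$. We identify $\fl'^0$ with $\fl^0=Y$ via
$\phi^\vee$, and we set $\hgt'=\hgt\circ\,\phi$. In the Frobenius case $\fl'=p\g$ and the next Lemma
is immediate.

\begin{Lemma}
The lattice $\fl'$ is a scaling of $\g'$.
\end{Lemma}

\begin{proof}
The element $d_\alpha\alpha'^\vee=\phi^\vee(\alpha^\vee)$ is primitive in $\phi^\vee(Y)$ because
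$\alpha^\vee$ is primitive in $Y$. For $h\in Y$ we have
$[\phi^\vee(h),e_{\alpha'}]=\langle\alpha,h\rangle d_\alpha e_{\alpha'}$. Moreover,
$\ad e_{\alpha'}$ and $\ad e_{\alpha'}^{(2)}$ send $d_\alpha e_{-\alpha'}$ to
$\phi^\vee(\alpha^\vee)$ and $-d_\alpha e_{\alpha'}$, respectively.

It remains to consider roots $\gamma'=\beta'+n\alpha'$ with $\beta\ne\pm\alpha$ and $n>0$. Here
$\ad e_{\alpha'}^{(n)}(e_{\beta'})=\pm\binom{r+n}ne_{\gamma'}$, where $\beta'-r\alpha'$ is the bottom
of the $\alpha'$-string through $\beta'$. We must show that $p$ divides $\binom{r+n}n$ when
$d_\beta=1$ and $d_\gamma=p$.

The function $d$ is constant on Weyl group orbits, and
$d_\delta\langle\varepsilon',\delta'^\vee\rangle=d_\varepsilon\langle\varepsilon,\delta^\vee\rangle$
for all roots $\delta$ and $\varepsilon$. Suppose that $d$ is not constant on some irreducible
component of $\Phi'$. Applying this identity to two non-orthogonal roots of different lengths shows
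that $d=p$ exactly on the long roots of the component, and that $p$ is the ratio of the squared root
lengths. A root string which contains roots of both lengths then has $p+1$ members, of which only the
two ends are long. Hence, $r+n=p$ and $0<n<p$, as required.
\end{proof}

Let $\Sigma=\{\tilde\lambda\mid\lambda\in X'\}$. The definitions give
\begin{equation}\label{pairing}
\langle\tilde\lambda+\rho,\alpha^\vee\rangle=d_\alpha\langle\lambda+\rho',\alpha'^\vee\rangle.
\end{equation}
In particular, $\lambda$ is dominant if and only if $\tilde\lambda$ is dominant. The following
calculation is the counterpart of the comparison of hook lengths in \cite[\S3.5]{MS}.

\begin{Lemma}\label{graphs}
The set $\Sigma$ is a union of connected components of $\Gamma$, and $\lambda\mapsto\tilde\lambda$ is an
isomorphism of labelled directed graphs from $\Gamma'$ onto $\Sigma$.
\end{Lemma}

\begin{proof}
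By \eqref{pairing}, for all $m\in\Z$ we have
$$\ell(\tilde\lambda,\alpha,m)=x_{\alpha^\vee}
     +d_\alpha\langle\lambda+\rho',\alpha'^\vee\rangle-m.$$
If $d_\alpha$ does not divide $m$ then $d_\alpha=p$ and the constant term is prime to $p$. So this
element is a unit and it does not give an edge. If $m=d_\alpha m'$ then
$\ell(\tilde\lambda,\alpha,m)=\ell'(\lambda,\alpha',m')$, and $\tilde\lambda-m\alpha$ is the image of
$\lambda-m'\alpha'$. Taking $m>0$ matches the edges which start at $\tilde\lambda$ with those which
start at $\lambda$. Taking $m<0$ does the same for the edges which end at these vertices.
\end{proof}

Hence, Theorem~\ref{comparison} gives an $R$-linear equivalence $\sF\colon\CC'\to\CC_\Sigma$. Being
$R$-linear, it restricts to an equivalence $\CC'^0\to\CC^0\cap\CC_\Sigma$.

\begin{Example}\label{spin}
Let $p=2$, $G=\mathrm{Spin}_{2n+1}$ and $G'=\mathrm{Sp}_{2n}$. Let $\phi$ be the inclusion of $X'=\Z^n$
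in $X=\Z^n\cup(\Z+\frac12)^n$. Then $\tilde\lambda=\lambda+(\frac12,\dots,\frac12)$, so $\Rep_\phi G$ is
the category of spin representations of~$G$.

Take $n=2$ and $\lambda=(1,1)$. Then $\Delta'(\lambda)$ has rank $5$ and
$\nabla'(\lambda)/\Delta'(\lambda)\cong L'(0)$. The lattice $\Delta(\tilde\lambda)$ is the third divided
power of the spin lattice, which has rank $4$. Its Gram matrix is diagonal, with the entries $1$, $3$ and
$6$ occurring $4$, $12$ and $4$ times. Hence, $\nabla(\tilde\lambda)/\Delta(\tilde\lambda)$ is the
$4$-dimensional spin module $L(\tilde0)$, as the Main Theorem predicts.
\end{Example}

\subsection{Reduction modulo $p$}
In this subsection we assume that we are in the Frobenius case. The construction of $\sF$ makes no use
of the Frobenius map. The next Lemma shows how this map reappears. If $M'\in\VV'$ and $M=\sF M'$ then we
use Theorem~\ref{comparison} to identify $\sW M$ with $\sW'M'$, and $(\sC M)_{\tilde\nu}$ with
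$(\sC'M')_\nu$.

\begin{Lemma}\label{Wilson}
Suppose that $v'\in M'_\mu$ and $v\in M_{\tilde\mu}$ satisfy $\bar v=\bar v'$. If $\alpha$ is simple and
$n\ge1$ then
$$\overline{e_\alpha^{(pn)}v}\equiv(-1)^n\,\overline{e_\alpha^{(n)}v'}\pmod{\fm\,\sC'M'}.$$
\end{Lemma}

\begin{proof}
Set $\nu=\mu+n\alpha$ and $\ell_j=\ell'(\nu,\alpha,j)=\ell(\tilde\nu,\alpha,pj)\in\fm$. Let $\epsilon$ be
the product of the units $\ell(\tilde\nu,\alpha,i)$ with $1\le i\le pn$ and $p\nmid i$. Since
$\ell(\tilde\nu,\alpha,i)\equiv-i\pmod\fm$, Wilson's theorem gives $\epsilon\equiv(-1)^n\pmod\fm$. Put
$u=w(v)-w'(v')$. Applying Lemma~\ref{components}(b) to both $M$ and $M'$ gives
\begin{equation}\label{difference}
\epsilon^{-1}\,\overline{e_\alpha^{(pn)}v}-\overline{e_\alpha^{(n)}v'}=\ell_1\cdots\ell_n\,\pi_\nu u.
\end{equation}

The set $\Omega=\{\eta\in X\mid\tilde\eta>\tilde\mu\}$ is cosaturated. By Lemma~\ref{components}(a),
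$\pi_\eta u=0$ for all $\eta\notin\Omega$. Hence, by Lemma~\ref{components}(c), $u$ is a sum of terms
$w'(u_\eta)$ with $\eta\in\Omega$ and $u_\eta\in M'_\eta$. Such a term contributes to $\pi_\nu u$ only if
$\eta\le\nu$. As $\alpha$ is simple, this forces $\eta=\nu-j\alpha$ with $0\le j<n$. Therefore,
$\ell_1\cdots\ell_{n-1}\pi_\nu u\in\sC'M'$ by Lemma~\ref{components}(b). So the right hand side of
\eqref{difference} lies in $\ell_n\sC'M'\subseteq\fm\,\sC'M'$.
\end{proof}

\subsection{The Main Theorem}
We now assemble the results of the last three subsections.

\begin{proof}[Proof of the Main Theorem]
By Corollary~\ref{blocks}(a) and Lemma~\ref{embedding}, the decomposition
$\CC=\CC_\Sigma\oplus\CC_{X\setminus\Sigma}$ induces a decomposition of $\Rep G$. The modules $L(\nu)$ and
$\nabla(\nu)$ are indecomposable and receive non-zero maps from $M(\nu)$. So they lie in $\CC_\Sigma$ if
$\nu\in\Sigma$, and in $\CC_{X\setminus\Sigma}$ otherwise. Hence, $\Rep_\phi G=\Rep G\cap\CC_\Sigma$, and
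this is a direct summand of $\Rep G$.

The conditions of Lemma~\ref{recognize} are preserved by $\sF$. For condition (c), note that
$\sF M'(\mu)=M(\tilde\mu)$, and that $M(\nu)$ has no non-zero maps to objects of $\CC_\Sigma$ if
$\nu\notin\Sigma$. Therefore, $\sF\nabla'(\lambda)\cong\nabla(\tilde\lambda)$ for all dominant $\lambda$.
By Lemma~\ref{embedding}, $\sF$ matches the lattices with $\nabla$-filtrations in $\Rep G'$ with those in
$\Rep_\phi G$. In both categories every lattice is the kernel of a map between such lattices, and every
object is the cokernel of a map between lattices. Hence, $\sF$ restricts to an equivalence
$\Rep G'\to\Rep_\phi G$.

Now $L(\nu)$ is the socle of $\nabla(\nu)/p\nabla(\nu)$, and $\Delta(\nu)$ is the smallest
subrepresentation of $\nabla(\nu)$ which is not contained in $p\nabla(\nu)$. The same is true for $G'$, so
(a) follows.

By Lemma~\ref{line bundles}, $K(\tilde\mu)$ has no non-zero maps to the derived category of the complement
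of $\Rep_\phi G$, so it belongs to $D^b(\Rep_\phi G)$. By the same Lemma, $K(\tilde\mu)$ and $\sF K'(\mu)$
represent the same functor on this category, so they are isomorphic. The map $\phi$ intertwines the actions
of the two Weyl groups, so $w_0\cdot\tilde\mu$ is the image of $w'_0\cdot\mu$. Taking cohomology proves~(b).

Finally, suppose that we are in the Frobenius case and that $N\in\Rep G'$ is killed by $p$. Then $\sF N$ is
also killed by $p$. By the classical Steinberg equivalence \cite[II.10.5]{Ja}, there is a natural
isomorphism $\sF N\cong\St\otimes V^{(1)}$, where $V=\Hom_{G_1}(\St,\sF N)^{(-1)}$ and $G_1$ is the
Frobenius kernel. We show that $V\cong N$, naturally in $N$.

The Lie ring $\fl'=p\g$ acts as zero on $N$, so $\sC'N=N$. The Lie ring $\fl^-$ acts as zero on $V^{(1)}$,
and $\St$ is generated over $U(\fl^-)$ by its highest weight vector $v^+$. So $\sC\sF N=v^+\otimes V^{(1)}$.
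Hence, the isomorphism $\sC\sF\cong\sC'$ gives a natural isomorphism of graded vector spaces
$\gamma\colon V\to N$.

Let $y\in V_\mu$. Choose a surjection $M'\to N$ with $M'\in\VV'$, lift $v^+\otimes y$ to a vector
$v\in(\sF M')_{\tilde\mu}$, and choose $v'\in M'_\mu$ with $\bar v'=\bar v$. The image of $v'$ in $N$ is
$\gamma(y)$. Since $e_\alpha^{(pn)}(v^+\otimes y)=v^+\otimes e_\alpha^{(n)}y$, Lemma~\ref{Wilson} shows that
$$\gamma(e_\alpha^{(n)}y)=(-1)^ne_\alpha^{(n)}\gamma(y),$$
for all simple roots $\alpha$ and all $n\ge1$. Fix a function $s\colon X\to\{\pm1\}$ such that
$s(\mu+\alpha)=-s(\mu)$ for all simple $\alpha$, and multiply $\gamma$ by $s(\mu)$ on $V_\mu$. The resulting
natural isomorphism is graded and $\U$-linear, so it is an isomorphism of representations of $G$. This
proves (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Jantzen}]
The inclusion of $\Delta(\lambda)$ in $\nabla(\lambda)$ generates the $\OO$-module
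$\Hom_G(\Delta(\lambda),\nabla(\lambda))$. So $\sF$ sends it to the inclusion of $\Delta(\tilde\lambda)$ in
$\nabla(\tilde\lambda)$, up to a unit. Now $J_i(\lambda)$ is the image of
$\Delta(\lambda)\cap p^i\nabla(\lambda)$ in $\Delta(\lambda)/p\Delta(\lambda)$. Hence,
$\sF J_i(\lambda)\cong J_i(\tilde\lambda)$, and (a) follows from part (c) of the Main Theorem. Part (b) holds
because $\Rep_\phi G$ is a direct summand of $\Rep G$.

A finitely generated $\OO$-module $N$ is determined by the dimensions of the spaces $p^jN/p^{j+1}N$. By part
(c) of the Main Theorem, $\sF$ multiplies each of these dimensions by $\dim\St=p^{|\Phi^+|}$. Taking
$N=H^i(\lambda)$ proves (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Schur}]
Let $G=\mathrm{GL}_n$. We may assume that $\Lambda'$ is non-empty. It is then a cosaturated set of partitions
of some integer $r'$. The finitely generated modules for the Schur algebra $\Sch_\OO(n,r)$ are the objects of
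$\Rep G$ whose simple subquotients are indexed by partitions of $r$. Since $0\le c<p$, a dominant weight
$\lambda$ is a partition if and only if $\tilde\lambda+(c^n)$ is a partition. Hence, $\det^c\otimes\sF(-)$
identifies the modules for $\Sch_\OO(n,r')$ with a direct summand of the category of modules for
$\Sch_\OO(n,r)$.

The algebra $\Sch_\OO(\Lambda)$ is the truncation of $\Sch_\OO(n,r)$ by the sum of the weight idempotents
indexed by $\Lambda$. So its module category is the quotient by the modules whose $\mu$-weight spaces vanish
for all $\mu\in\Lambda$. As $\Lambda$ is cosaturated, these are the modules which have no simple subquotient
indexed by $\Lambda$. The same description applies to $\Lambda'$. By part (a) of the Main Theorem, our
equivalence matches these two subcategories, so it induces the required Morita equivalence.
\end{proof}

\end{document}
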